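\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,thmtools}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true]{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Proposition,numberlike=thm]{prop}
\declaretheorem[name=Lemma,numberlike=thm]{lemma}
\declaretheorem[name=Corollary,numberlike=thm]{cor}
\declaretheorem[name=Definition,style=definition,qed=$\blacktriangle$,numberlike=thm]{defn}
\declaretheorem[name=Example,style=definition,qed=$\blacktriangle$,numberlike=thm]{ex}
\declaretheorem[name=Remark,style=definition,qed=$\blacktriangle$,numberlike=thm]{rmk}
\declaretheorem[name=Question,style=definition,qed=$\blacktriangle$,numberlike=thm]{quest}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
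\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}

\title{Locally minimizing submanifolds of codimension two\\ in flat tori are calibrated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed oriented submanifold of codimension two in a flat torus of any dimension $n \geq 4$ which is a local minimum of volume is calibrated by a parallel form. If $n$ is even, it is a complex hypersurface for an orthogonal complex structure. If $n$ is odd, its product with a circle is one. It is enough to assume that the volume cannot be decreased to order $2(n-3)$. For $n=4$ this is ordinary stability, and the result is a theorem of Micallef.

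The proof translates the submanifold in imaginary directions. Local minimality forces all these translates to be minimal, and together they form the zero set of a theta function whose logarithm has constant complex Laplacian. We show that such a function is entire and almost periodic, and we read off the complex structure from its zero set.
\end{abstract}

\tableofcontents

\section{Introduction} \label{sec:intro}

Let $L$ be a closed oriented submanifold of a Riemannian manifold $(M,g)$. If $L$ is calibrated by a parallel form, then it has least volume in its homology class~\cite{HL}, and its second fundamental form and normal connection are strongly constrained. Karigiannis and Mart\'in-Merch\'an~\cite{KM} determined these constraints for the classical calibrations. They asked when a complete stable minimal submanifold which satisfies them is in fact calibrated by a globally defined parallel form~\cite[Section 3.5]{KM}.

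The model for this question is the work of Micallef~\cite{M1,M2}. He proved that an oriented stable minimal surface in a flat $4$-torus is holomorphic for some orthogonal complex structure if it is closed, and that the same holds in $\R^4$ if it is complete and parabolic. In large codimension the statement for tori is false~\cite{AM}. There has been much recent progress under additional hypotheses, for example in~\cite{EFM,FS,LW,ST}, but these theorems concern surfaces and use the Riemann surface structure. In higher dimensions, Lawson and Simons~\cite{LS} showed that stable currents in $\C\mathbb P^m$ are complex. There the curvature of the ambient space singles out the complex structure. In a flat space the complex structure has to be produced from $L$, and we know of no earlier theorem of this kind for closed submanifolds of dimension greater than two.

In this paper we prove such a theorem in codimension two, in every dimension, and with no hypothesis on the extrinsic geometry. Let $L^{n-2}$ be closed, connected, oriented, and immersed in a flat torus $T^n$, with $n \geq 4$. We say that $L$ is \emph{stable to order $k$} if no smooth variation $L_t$ decreases the volume by as much as a positive multiple of $|t|^k$ as $t \to 0$ (Definition~\ref{defn:stable}). We prove in Theorem~\ref{thm:main} that
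\begin{equation} \label{eq:intro}
\text{$L$ is stable to order $2(n-3)$} \iff \text{$L$ is a local minimum of volume} \iff \text{$L$ is calibrated by $\star\omega$,}
\end{equation}
where $\omega$ is the K\"ahler form of some orthogonal complex structure on a linear subspace of $\R^n$. Classical theta functions provide a calibrated cycle in every integral homology class of codimension two (compare~\cite{La}), so the \emph{global} minimizers were already understood. The content of~\eqref{eq:intro} is that there are no other local minimizers. For $n=4$ it is Micallef's theorem. For $n \geq 5$ we do not know whether stability to order two would suffice.

The proof has a variational half and a complex analytic half. A real analytic $L$ lies in a canonical complex hypersurface of $\C^n/\Lambda$, where $T^n = \R^n/\Lambda$. Slicing this hypersurface by $\imag z = b$ gives submanifolds $L_b$ of $T^n$, whose mean curvatures $H_b$ satisfy
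\[ \Delta_b \Vol(L_b) = 2 \int_{L_b} |H_b|^2 . \]
Thus, on average, passing to $L_b$ costs less volume than can be regained by moving along $H_b$. So if $L$ is a local minimum, then every $L_b$ is minimal. In this case the hypersurface is the zero set of what we call a \emph{harmonic theta function}. Most of the work goes into classifying these zero sets (Theorems~\ref{thm:entire} and~\ref{thm:isotropic}).

\textbf{Notation and conventions.} Throughout, $n \geq 4$, $\Lambda \subset \R^n$ is a lattice with dual lattice $\Lambda^*$, and $T = \R^n/\Lambda$. The mean of a function over $T$ is written $\langle \cdot \rangle$. Points of $\C^n$ are written $z = x+ib$. The product $z \cdot w = \sum z_j w_j$ is complex \emph{bilinear}, and $|z|$ is the Hermitian norm. A nonzero vector $\nu$ is \emph{null} if $\nu \cdot \nu = 0$, and a subspace $V \subset \C^n$ is \emph{isotropic} if $V \cdot V = 0$. We put $\partial_j = \partial/\partial z_j$, write $\nabla = (\partial_1, \ldots, \partial_n)$ on holomorphic functions, and define
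\[ \Box = \sum_j \partial_j^2 = \tfrac14 \big( \Delta_x - \Delta_b - 2i \, \nabla_x \cdot \nabla_b \big). \]
On holomorphic functions $\Box = \Delta_x$. The tube over an open set $\Omega \subset \R^n$ is $\cT(\Omega) = \R^n + i\Omega$, and $B_r \subset \R^n$ is the open ball of radius $r$ about the origin.

\section{Calibrated geometry and harmonic theta functions} \label{sec:theta}

This section is independent of the variational problem. We describe the relevant calibrations in terms of null vectors, introduce harmonic theta functions, and determine their zero sets.

\subsection{Calibrations of codimension two and null hypersurfaces}

\begin{ex} \label{ex:calibration}
Let $W \subset \R^n$ be a nonzero subspace with an orthogonal complex structure $J$, and let $\omega$ be its K\"ahler form, extended by zero on $W^{\perp}$. By Wirtinger's inequality~\cite{HL}, the $(n-2)$-form $\star\omega$ is a calibration. It calibrates exactly those planes whose oriented normal plane is a complex line in $W$. A submanifold calibrated by $\star\omega$ is therefore locally the product of $W^{\perp}$ with a complex hypersurface in $W$. If $n$ is even, we can extend $J$ to $\R^n$, and the submanifold is then a complex hypersurface.
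\end{ex}

If $\nu_1, \nu_2$ is an oriented orthonormal basis for the normal plane of an oriented $(n-2)$-plane, we call $\nu = \nu_1 - i\nu_2$ a \emph{null normal}. The line $\C\nu$ does not depend on the basis.

\begin{lemma} \label{lemma:isotropic}
If the null normals of a family of oriented $(n-2)$-planes lie in an isotropic subspace $V$, then all these planes are calibrated by a single form $\star\omega$ as in Example~\ref{ex:calibration}.
\end{lemma}
\begin{proof}
Isotropy says that $V$ and $\ol V$ are Hermitian orthogonal. Let $W$ be the space of real points of $V \oplus \ol V$, and let $J$ act as $i$ on $V$ and as $-i$ on $\ol V$. Then $J$ is an orthogonal complex structure on $W$, and $J\nu_1 = \nu_2$ whenever $\nu_1 - i\nu_2 \in V$.
\end{proof}

\begin{defn} \label{defn:null}
A smooth complex hypersurface $Z$ in an open subset of $\C^n$ is \emph{null} if each tangent space has the form $\{ w : w \cdot \nu = 0 \}$ with $\nu$ null. Near a point of $Z$, choose $e \in \C^n$ with $e \cdot \nu \neq 0$, and define a holomorphic function $\lambda$ by the condition $z - \lambda(z) e \in Z$. We call $\lambda$ an \emph{adapted function} for $Z$.
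\end{defn}

\begin{lemma} \label{lemma:adapted}
Let $\lambda$ be an adapted function, with Hessian $M$. Then $\nabla\lambda \cdot \nabla\lambda = 0$, $M \nabla\lambda = 0$, and $M$ has rank at most $n-2$. The function $\Box\lambda$ is constant in the direction $e$. For small $t \in \C$, the function $\lambda$ is constant along the line $z + t\nabla\lambda(z)$, and
\begin{equation} \label{eq:riccati}
(\Box\lambda)\big(z + t\nabla\lambda(z)\big) = \tr \big( M(z) (I + tM(z))^{-1} \big).
\end{equation}
\end{lemma}
\begin{proof}
The level sets of $\lambda$ are translates of $Z$, so $\nabla\lambda$ is null. Also $\lambda(z+se) = \lambda(z)+s$, so $e \cdot \nabla\lambda = 1$ and $\Box\lambda$ is constant along $e$. Differentiation gives $M\nabla\lambda = Me = 0$, and the vectors $\nabla\lambda$ and $e$ are independent. It follows that $\nabla\lambda$ and $\lambda$ are constant along the integral curves of $\nabla\lambda$, which are therefore lines. Differentiating $\nabla\lambda(z + t\nabla\lambda(z)) = \nabla\lambda(z)$ in $z$ gives~\eqref{eq:riccati}.
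\end{proof}

\subsection{Harmonic theta functions}

Let $E$ be an alternating form which is integral on $\Lambda$, extended bilinearly to $\C^n$. Choose $\chi \colon \Lambda \to \{\pm 1\}$ with $\chi(\ell+\ell') = \chi(\ell)\chi(\ell')(-1)^{E(\ell,\ell')}$. Then $\chi(\ell) e^{\pi i E(\ell,z)}$ is a factor of automorphy. It defines a holomorphic line bundle on $\C^n/\Lambda$ whose first Chern class corresponds, up to sign, to $E$.

\begin{defn} \label{defn:theta}
Let $\Omega \subset \R^n$ be open and convex, and let $a \in \C$. A \emph{harmonic theta function} of type $(E,\chi,a)$ on $\cT(\Omega)$ is a holomorphic function $\Phi \not\equiv 0$ such that
\begin{align}
\Phi(z+\ell) & = \chi(\ell) e^{\pi i E(\ell,z)} \Phi(z) \quad \text{for all $\ell \in \Lambda$}, \label{eq:automorphy} \\
\Phi \, \Box\Phi - \nabla\Phi \cdot \nabla\Phi & = -a\Phi^2. \label{eq:bilinear}
\end{align}
Away from the zeros, equation~\eqref{eq:bilinear} reads $\Box \log\Phi = -a$. We associate to $\Phi$ the functions
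\[ u(x,b) = \log|\Phi(x+ib)| + \pi E(x,b), \qquad \psi(b) = \langle u(\cdot,b) \rangle, \qquad U = u - \psi. \]
Note that $u$ is $\Lambda$-periodic in $x$.
\end{defn}

The function $\psi$ is the analogue of the Ronkin function of a Laurent polynomial~\cite{PR}. It is finite, because $\Phi(\cdot + ib)$ is real analytic and not identically zero.

\begin{ex}
Let $\nu^1, \ldots, \nu^p$ span an isotropic subspace. Then $\Box \log \vartheta(\nu^1 \cdot z, \ldots, \nu^p \cdot z) = 0$ for every holomorphic function $\vartheta$. Hence a classical theta function for an orthogonal complex structure on $T$ gives a harmonic theta function, after multiplication by the exponential of a quadratic polynomial. Products of such functions, for different complex structures, are again examples.
\end{ex}

From now on, $C$ and $O(1)$ denote quantities bounded in terms of $\Lambda$ and $a$ only, unless we say otherwise. Let $\Gamma$ be the Green function of $T$, with $\Delta\Gamma = \delta - \Vol(T)^{-1}$ and mean zero. It is bounded above, and $|\nabla^j \Gamma| \leq C \operatorname{dist}(\cdot,0)^{2-n-j}$ for $j \leq 2$.

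\begin{prop} \label{prop:basic}
Let $\Phi$ be a harmonic theta function on $\cT(\Omega)$.
\begin{enumerate}
\item[(a)] The smooth part of the zero set of $\Phi$ is null.
\item[(b)] The constant $a$ is real and nonnegative, $\psi$ is convex, and $\Delta\psi = 2a$.
\item[(c)] For every $b \in \Omega$, the distribution $\mu_b = \Delta_x u(\cdot,b) + a$ is a positive periodic measure on $\R^n$ with mean $a$. The ratio
\[ \theta_b(y,r) = \frac{\mu_b(B(y,r))}{|S^{n-1}| \, r^{n-2}} \]
is nondecreasing in $r$. It is at most $C$ if $r \leq 1$, and it is at least $1$ if $\Phi(y+ib) = 0$.
\item[(d)] We have $U(\cdot,b) = \Gamma * \mu_b \leq C$. If harmonic theta functions $\Phi_j$ of the same type converge locally uniformly to $\Phi$, then $u_j(\cdot,b) \to u(\cdot,b)$ in $L^1(T)$ for every $b$.
\end{enumerate}
\end{prop}
\begin{proof}
Near a smooth point of the zero set, write $\Phi = \lambda^m e^h$ with $\nabla\lambda \neq 0$. The double pole of $\Box\log\Phi$ must vanish, which gives (a). We can therefore take $\lambda$ to be adapted. Since $\nabla\lambda \cdot \nabla\lambda = 0$, the distribution $\Box \log|\lambda|^2 = \sum \partial_j (\partial_j\lambda/\lambda)$ is the locally integrable function $\Box\lambda/\lambda$. Hence
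\begin{equation} \label{eq:linear}
\Box \log|\Phi|^2 = -a
\end{equation}
as distributions, away from the singular points of the zero set. These form an analytic set of real codimension at least four. So locally there are cutoff functions with values in $[0,1]$, vanishing near this set and tending to $1$ almost everywhere, whose gradients tend to zero in $L^3$. The gradient of a plurisubharmonic function is in $L^{3/2}_{\mathrm{loc}}$ by~\cite[Theorem 4.1.8]{H2}. Thus~\eqref{eq:linear} holds everywhere.

Let $u_{\eps}$ be the convolution of $u$ with a radial mollifier on $\C^n$. Then $u_{\eps} - \pi E(x,b)$ is smooth and plurisubharmonic, and $u_{\eps}$ decreases pointwise to $u$ as $\eps \to 0$. In particular the convergence is in $L^1(T)$ for each fixed $b$. The real part of the Levi form is a positive multiple of the matrix
\[ S_{\eps} = \nabla_x^2 u_{\eps} + \nabla_b^2 u_{\eps} \geq 0. \]
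Averaging this inequality and the mollified equation~\eqref{eq:linear} over $x$, we find that $\langle u_{\eps} \rangle$ is convex with Laplacian $2a$. This gives (b). Now the real and imaginary parts of~\eqref{eq:linear} are
\[ \Delta_b u_{\eps} - \Delta_x u_{\eps} = 2a, \qquad \nabla_x \cdot \nabla_b u_{\eps} = 0. \]
Put $\mu^{\eps} = \Delta_x u_{\eps} + a$. The two equations give $\tr S_{\eps} = 2\mu^{\eps}$ and $\operatorname{div}_x S_{\eps} = \nabla_x \mu^{\eps}$. So $\mu^{\eps} \geq 0$, and for fixed $b$ and $y$ the vector field $(\mu^{\eps} I - S_{\eps})(x-y)$ has divergence $(n-2)\mu^{\eps}$. Since $S_{\eps} \geq 0$, we obtain
\[ (n-2) \int_{B(y,r)} \mu^{\eps} \leq r \int_{\partial B(y,r)} \mu^{\eps}. \]
This is the monotonicity in (c) for $\mu^{\eps}$, and it passes to the weak limit $\mu_b$. The upper bound follows by comparison with $r=1$ and periodicity. Jensen's formula says that the mean of $u(\cdot,b)$ over $\partial B(y,r)$ has derivative
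\begin{equation} \label{eq:jensen}
\frac{\theta_b(y,r)}{r} - \frac{ar}{n}
\end{equation}
with respect to $r$. If $\Phi(y+ib)=0$, then this mean exceeds $\log r$ by at most a constant as $r \to 0$. By monotonicity, this forces $\theta_b(y,r) \geq 1$ for all $r$.

The first assertion of (d) is Green's formula. It shows that the functions $U_j(\cdot,b)$ are relatively compact in $L^1(T)$. It also shows that $\psi_j(b)$ is within $C$ of $\max u_j(\cdot,b)$, and so is bounded. Since $u_j(\cdot,b) \to u(\cdot,b)$ almost everywhere, the second assertion follows.
\end{proof}

\subsection{Harmonic theta functions are entire}

We continue $\Phi$ across the boundary of a tube by reconstructing it from its values on small circles which are almost tangent to the boundary. It is essential that the constant $\kappa$ below does not depend on the scale $\rho$.

\begin{lemma} \label{lemma:circle}
There is $\kappa \in (0,1)$, depending only on $\Lambda$ and $a$, with the following property. Let $\Phi$ be a harmonic theta function on $\cT(\Omega)$, let $z_0 = x_0 + ib_0$, and let $0 < \rho \leq 1$. Suppose that $\Omega$ contains the closed disc $\{ b_0 + v : v \perp \xi, \ |v| \leq \rho \}$ for some unit vector $\xi \in \R^n$. Then there exist a real unit vector $e \perp \xi$ and $\sigma \in [\rho/4, \rho/2]$ such that $\Phi$ has no zero on
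\[ Q = \{ x + ib_0 + \zeta e : x \in \R^n, \ |x - x_0| \leq \kappa\rho, \ \zeta \in \C, \ |\zeta| = \sigma \}. \]
\end{lemma}
\begin{proof}
Fix a smooth radial function $\varphi \geq 0$ on $\R^n$ of integral one, supported in $\{ \frac12 \leq |y| \leq 1 \}$. Let $\varphi_{\rho} = \rho^{-n}\varphi(\cdot/\rho)$, and let $\wt u = u * \varphi_{\rho}$, where the convolution is in $x$ only. From~\eqref{eq:jensen} and the upper bound on $\theta_b$ we get
\begin{equation} \label{eq:I}
u(y,b) = \wt u(y,b) - I(y,b) + O(1), \qquad \text{where} \quad I(y,b) = \int_0^{\rho/2} \theta_b(y,r) \, \frac{dr}{r} \geq 0.
\end{equation}

We first estimate $\wt u$. By Proposition~\ref{prop:basic} and summation over dyadic shells,
\[ |\nabla_x^j \wt u(x,b)| \leq C \int_T \big( \rho + \operatorname{dist}(x,y) \big)^{2-n-j} \, d\mu_b(y) \leq C\rho^{-j}, \qquad j = 1,2. \]
The same bounds hold for $u_{\eps} * \varphi_{\rho}$. Moreover $|S_{\eps} * \varphi_{\rho}| \leq 2\mu^{\eps} * \varphi_{\rho} \leq C\rho^{-2}$. Hence $|\nabla_b^2 (u_{\eps} * \varphi_{\rho})| \leq C\rho^{-2}$, and this bound passes to the limit $\wt u$. So for every unit vector $e \perp \xi$ there is an affine function $A(t)$ such that
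\begin{equation} \label{eq:affine}
\wt u(x_0 + se, b_0 + te) = A(t) + O(1) \qquad \text{for $|s+it| \leq \rho$}.
\end{equation}

Next we choose $e$. We have $I(y,b_0) \leq C \int_{B(y,\rho)} |y-y'|^{2-n} \, d\mu_{b_0}(y')$. The mean of $|y-y'|^{2-n}$, as $y$ ranges over the $(n-1)$-dimensional disc of radius $\rho/8$ about $x_0$ orthogonal to $\xi$, is at most $C\rho^{2-n}$. Hence the mean of $I(\cdot,b_0)$ over this disc is at most $C$. Choose a unit vector $e \perp \xi$ and $0 \leq s_0 \leq \rho/8$ with $I(x_0 + s_0 e, b_0) \leq C$.

Write $\zeta = s+it$. Since $E(e,e)=0$, the function $E(x_0+se, b_0+te)$ is affine in $(s,t)$. Thus $u(x_0+se,b_0+te) - A(t) = \log|g(\zeta)|$ for a holomorphic function $g$ on $\{ |\zeta| < \rho \}$. By~\eqref{eq:I} and~\eqref{eq:affine},
\[ \log|g(\zeta)| = -I(x_0+se, b_0+te) + O(1). \]
So $|g| \leq C$ and $|g(s_0)| \geq 1/C$. After rescaling to the unit disc, the functions with these two properties form a compact family which does not contain zero. Hence there is $\sigma \in [\rho/4,\rho/2]$ such that $|g| \geq 1/C$ on $|\zeta| = \sigma$, with a larger $C$. That is, $I \leq C$ along this circle.

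Finally, suppose that $\Phi(y'+ib) = 0$ and $|y'-y| \leq \kappa\rho$. Then $\theta_b(y,r) \geq 2^{2-n}\theta_b(y',r/2) \geq 2^{2-n}$ for $r \geq 2\kappa\rho$, so $I(y,b) \geq 2^{2-n}\log(1/4\kappa)$. If $\kappa$ is small enough, this cannot happen at a point $y+ib$ of our circle.
\end{proof}

\begin{lemma} \label{lemma:reconstruct}
In the situation of Lemma~\ref{lemma:circle}, let $D \subset \C^n$ be the open ball of radius $\kappa\rho/3$ about $z_0$. There is a holomorphic map $\cR$, from a neighbourhood of $\Phi|_Q$ in $C^0(Q)$ to the space of holomorphic functions on $D$, such that
\[ \cR(\Phi'|_Q) = \Phi' \quad \text{on $D \cap \cT(\Omega)$} \]
for every harmonic theta function $\Phi'$ on $\cT(\Omega)$ of the same type whose restriction lies in this neighbourhood.
\end{lemma}
\begin{proof}
Let $d$ be the number of zeros of $\zeta \mapsto \Phi(z_0 + \zeta e)$ in $|\zeta| < \sigma$. For $\Phi'$ near $\Phi$ in $C^0(Q)$, the function $\zeta^{-d}\Phi'(x+ib_0+\zeta e)$ has a continuous logarithm on $\{ |x-x_0| \leq \kappa\rho, \ |\zeta| = \sigma \}$, which we can choose to depend holomorphically on $\Phi'$. Let
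\[ c_j(x) = \frac{1}{2\pi i} \oint_{|\zeta|=\sigma} \zeta^{j-1} \log\big( \zeta^{-d} \Phi'(x+ib_0+\zeta e) \big) \, d\zeta, \qquad 0 \leq j \leq d. \]
Let $P(c_1,\ldots,c_d)$ be the coefficient of $\zeta^{-d}$ in $\exp(\sum_{j=1}^d c_j \zeta^{-j})$. It is a polynomial, equal to $1$ if $d=0$.

Suppose that $\Phi'$ is a harmonic theta function. On $|\zeta| \leq \sigma$ we can write $\Phi'(x+ib_0+\zeta e) = e^{h(\zeta)} \prod_{l=1}^d (\zeta - \zeta_l)$. Then $e^{c_0} = e^{h(0)}$, and $c_j$ is the coefficient of $\zeta^{-j}$ in $\sum_l \log(1 - \zeta_l/\zeta)$ for $j \geq 1$. Hence
\begin{equation} \label{eq:reconstruct}
\Phi'(x+ib_0) = e^{c_0(x)} P\big( c_1(x), \ldots, c_d(x) \big).
\end{equation}
Differentiating under the integral and using $\Box\log\Phi' = -a$, we see that the functions $c_0 + \frac{a}{2n}|x-x_0|^2$ and $c_1, \ldots, c_d$ are \emph{harmonic}. So they are the Poisson integrals of their values on $|x-x_0| = \kappa\rho$.

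The Poisson kernel of a ball of radius $R$ extends holomorphically to the concentric complex ball of radius $R/3$, because $\real\,(z-y)\cdot(z-y) > 0$ when $y$ is real, $|y|=R$, and $|z| < R/3$. For arbitrary $\Phi'$ we define $\cR(\Phi')$ by the right side of~\eqref{eq:reconstruct}, with each $c_j$ replaced by the holomorphic function obtained in this way from its boundary values. If $\Phi'$ is a harmonic theta function, then $\cR(\Phi')$ and $\Phi'$ agree on $D \cap (\R^n + ib_0)$, and hence on the convex set $D \cap \cT(\Omega)$.
\end{proof}

\begin{thm} \label{thm:entire}
Every harmonic theta function on $\cT(B_r)$ extends to a harmonic theta function on $\C^n$. The function $\psi$ is then a convex quadratic polynomial with $\Delta\psi = 2a$.
\end{thm}
\begin{proof}
Suppose that $\Phi$ is defined on $\cT(B_R)$, and let $\rho = \min\{1, \kappa R/6\}$. For a unit vector $\xi$, put $b_0 = (R - \rho^2/R)\xi$. Since $|b_0|^2 + \rho^2 < R^2$, the two lemmas apply at $x_0+ib_0$ for every $x_0 \in \R^n$. They extend $\Phi$ to the ball of radius $\kappa\rho/3$ about that point. If two such balls meet, then their intersection is convex and meets the segment joining the centres, which lies in $\cT(B_R)$. So the extensions agree. Since $\rho^2/R \leq \kappa\rho/6$, we have extended $\Phi$ to $\cT(B_{R+\kappa\rho/6})$. Equations~\eqref{eq:automorphy} and~\eqref{eq:bilinear} persist by analytic continuation. As $\rho$ is nondecreasing in $R$, iteration reaches all of $\C^n$.

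By Proposition~\ref{prop:basic}(b), the second derivatives of $\psi$ are bounded harmonic functions on $\R^n$, so they are constant.
\end{proof}

\subsection{Almost periodicity and the zero set}

Fix a type $(E,\chi,a)$, and let $\cS$ be the set of entire harmonic theta functions of this type, with the topology of locally uniform convergence. By Proposition~\ref{prop:basic}(d), every $\Phi \in \cS$ satisfies
\begin{equation} \label{eq:growth}
\log|\Phi(x+ib)| \leq \psi(b) - \pi E(x,b) + C,
\end{equation}
and the Hessian of the polynomial $\psi$ lies between $0$ and $2aI$. We regard $U$ as a function on $\C^n$.

\begin{lemma} \label{lemma:compact}
Let $\Phi \in \cS$ and $w_j \in \C^n$. There are $\Phi_j \in \cS$, equal to $\Phi(\cdot + w_j)$ up to nowhere vanishing factors, such that $U_j = U(\cdot + w_j)$ and a subsequence of $\Phi_j$ converges in $\cS$.
\end{lemma}
\begin{proof}
For $c_j \in \C^*$ and $k_j \in \Lambda^*$, the function
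\[ \Phi_j(z) = c_j \, e^{2\pi i k_j \cdot z} \, e^{-\pi i E(z,w_j)} \, \Phi(z+w_j) \]
lies in $\cS$. Direct substitution shows that $u_j - u(\cdot + w_j)$ is an affine function of $b$ alone, so $U_j = U(\cdot+w_j)$. Choose $c_j$ and $k_j$ so that $\psi_j(0)=0$ and $|\nabla\psi_j(0)| \leq C$. By~\eqref{eq:growth} and Montel's theorem, a subsequence converges. The limit is nonzero, because $|\Phi_j|$ is periodic on $\R^n$ with maximum at least $e^{\psi_j(0)} = 1$.
\end{proof}

The next lemma says that $\cS$ is finite dimensional. Its proof follows the compact operator method familiar from Douady's work~\cite{D}.

\begin{lemma} \label{lemma:family}
Suppose that $\Phi_j \to \Phi$ in $\cS$. After passing to a subsequence, there exist a ball $Y \subset \C^N$ about the origin, a family $\Phi^{\tau} \in \cS$ which is holomorphic in $(\tau,z) \in Y \times \C^n$, and points $\tau_j \to 0$, such that $\Phi^{\tau_j} = \Phi_j$ and $\Phi^0 = \Phi$.
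\end{lemma}
\begin{proof}
Let $K$ be the closure of $\cT(B_1)$, and let $\cB$ be the Banach space of continuous functions on $K$ satisfying~\eqref{eq:automorphy}. These are the continuous sections of a line bundle over the compact space $K/\Lambda$. Fix $\rho < \kappa/4$. Cover $K$ by the $\Lambda$-translates of finitely many balls of radius $\kappa\rho/4$ whose centres $x_0+ib_0$ satisfy $|b_0| \leq 1-\rho^2$. At each centre, apply Lemma~\ref{lemma:reconstruct} to $\Phi$, with $\Omega = B_1$ and with $\xi$ parallel to $b_0$. Transport the resulting maps by~\eqref{eq:automorphy}, and combine them with a smooth periodic partition of unity. We obtain a holomorphic map $\cR$ from a neighbourhood of $\Phi$ in $\cB$ to the $C^1$ sections in $\cB$, which fixes every element of $\cS$ in this neighbourhood.

The derivative of $\cR$ at $\Phi$ is a compact operator on $\cB$, so $\mathrm{Id} - \cR$ is a Fredholm map near $\Phi$. By the implicit function theorem, its zeros near $\Phi$ lie in a finite dimensional complex submanifold of $\cB$. Let $X$ be the set of points of this submanifold which are holomorphic and satisfy~\eqref{eq:bilinear} on $\cT(B_1)$. These conditions are the vanishing of a family of holomorphic functions, since they can be written using test functions and Cauchy integrals. So $X$ is an analytic set. By Theorem~\ref{thm:entire}, near $\Phi$ it coincides with $\cS$. By resolution of singularities~\cite{BM}, a neighbourhood of $\Phi$ in $X$ is the image of a complex manifold under a proper holomorphic map. Lift the points $\Phi_j$, pass to a convergent subsequence, and let $Y$ be a small coordinate ball about the limit.

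The resulting family is holomorphic on $Y \times \cT(B_1)$. The polynomials $\psi^{\tau}$ are uniformly bounded above on $B_1$, and by~\eqref{eq:growth} the numbers $\psi^{\tau}(0)$ are bounded below. So the coefficients of $\psi^{\tau}$ are bounded, and by~\eqref{eq:growth} the family is bounded on compact subsets of $\C^n$. Its Taylor series in $z$ therefore converges locally uniformly on $Y \times \C^n$, where the family is thus holomorphic.
\end{proof}

Recall that a bounded continuous function on a real vector space is \emph{almost periodic} if its translates are relatively compact in the uniform norm. Such a function is a uniform limit of trigonometric polynomials~\cite{Lo}.

\begin{prop} \label{prop:almost-periodic}
Let $\Phi \in \cS$ and $k \in \Lambda^*$. Then $\wh U_k(b) = \langle U(x,b) e^{-2\pi i k \cdot x} \rangle$ is an almost periodic function of $b$.
\end{prop}
\begin{proof}
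The function is bounded and continuous by Proposition~\ref{prop:basic}(d). By Lemma~\ref{lemma:compact}, it is enough to prove the following. If $\Phi_j \to \Phi$ in $\cS$, and $\varphi \colon T \to [0,1]$ is continuous, then along a subsequence
\begin{equation} \label{eq:uniform}
\langle U_j(\cdot,b) \varphi \rangle \to \langle U(\cdot,b) \varphi \rangle \qquad \text{\emph{uniformly} in $b \in \R^n$.}
\end{equation}
Take the family $\Phi^{\tau}$ of Lemma~\ref{lemma:family}, and put $\Psi(b,\tau) = \psi^{\tau}(b)$. The function $\Psi$ is continuous, and it is subharmonic in $\tau$ because $\log|\Phi^{\tau}(z)|$ is. For a test function $\eta \geq 0$ on $Y$, consider the polynomial
\[ b \mapsto \int_Y \Psi(b,\tau) \, \Delta_{\tau}\eta \; d\tau. \]
It is nonnegative. It is also harmonic, since $\Delta_b\Psi = 2a$ does not depend on $\tau$. Hence it is constant. We conclude that $\Psi(b,\cdot) - \Psi_0$ is harmonic on $Y$ for every $b$, where $\Psi_0 = \Psi(0,\cdot)$.

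It follows that the continuous functions
\[ g_b(\tau) = \big\langle \big( U^{\tau}(\cdot,b) + \Psi_0(\tau) \big) \varphi \big\rangle, \qquad g_b^*(\tau) = \big\langle \big( U^{\tau}(\cdot,b) + \Psi_0(\tau) \big) (1-\varphi) \big\rangle \]
are both subharmonic, and $g_b + g_b^* = \Psi_0$. Since $U^{\tau} \leq C$, both are bounded above near $\tau=0$ independently of $b$, and hence also below. Let $A_r$ denote averaging over balls of radius $r$ in $Y$. Then
\[ 0 \leq A_r g_b - g_b \leq A_r\Psi_0 - \Psi_0. \]
The right side does not depend on $b$, and it tends to zero locally uniformly as $r \to 0$. For fixed $r$, the functions $A_r g_b$ are Lipschitz near $0$, uniformly in $b$. So the family $\{ g_b \}$ is equicontinuous at $\tau = 0$, which gives~\eqref{eq:uniform}.
\end{proof}

We can now determine the zero set. The last step is a version of the classical fact that a subvariety of a complex torus with degenerate Gauss map is invariant under a subtorus~\cite{GH}.

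\begin{thm} \label{thm:isotropic}
Let $\Phi \in \cS$. Let $Z$ be a connected complex manifold of dimension $n-1$, and let $\iota \colon Z \to \C^n/\Lambda$ be a holomorphic immersion into the zero set of $\Phi$. Then the normal vectors $\nu(p)$, for $p \in Z$, span an isotropic subspace $V$ of $\C^n$.
\end{thm}
\begin{proof}
For $w \in \C^n$, let $g_k(w)$ be the $k$-th Fourier coefficient of the function $x \mapsto U(x+w)$ on $T$. Then $g_k(w) = e^{2\pi i k \cdot \real w} \, \wh U_k(\imag w)$, which is almost periodic on $\C^n$. Write the characters of $\C^n$ as $w \mapsto e^{i \real(\eta \cdot w)}$ with $\eta \in \C^n$. There is a countable subgroup $\Xi \subset \C^n$ such that every $g_k$ is a uniform limit of linear combinations of characters from $\Xi$. Let $G$ be the compact metrizable group dual to the discrete group $\Xi$, and let $\varpi \colon \C^n \to G$ be the natural homomorphism. Each $g_k$ is the composition of $\varpi$ with a continuous function on $G$.

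By Baire's theorem, a dense set of points $p \in Z$ has the following two properties:
\begin{itemize}
\item $\iota(p)$ is a smooth point of the zero set of $\Phi$;
\item if $\eta \in \Xi$ and $\eta \cdot \nu(p) = 0$, then $\eta \cdot \nu$ vanishes identically on $Z$.
\end{itemize}
Fix such a $p$, and lift $\iota(p)$ to $z_0 \in \C^n$. By Proposition~\ref{prop:basic}(a), Lemma~\ref{lemma:adapted}, and analytic continuation, $\Phi$ vanishes on the whole line $z_0 + \C\nu(p)$. By the second property, every character of $G$ which is trivial on $\varpi(\C\nu(p))$ is trivial on $\varpi(V)$. So, by Pontryagin duality, $\varpi(V)$ lies in the closure of $\varpi(\C\nu(p))$.

Let $w \in V$, and choose $w_j \in \C\nu(p)$ with $\varpi(w_j) \to \varpi(w)$. Apply Lemma~\ref{lemma:compact} to the translations $z_0 + w_j$. The limit $\Phi_{\infty}$ vanishes at the origin. By Proposition~\ref{prop:basic}(d), the Fourier coefficients of $U_{\infty}$ on $\R^n$ are $\lim g_k(z_0+w_j) = g_k(z_0+w)$. So $U_{\infty} = U(\cdot + z_0 + w)$ almost everywhere on $\R^n$, and in fact everywhere, because the exponentials of both sides are continuous. Hence $\Phi(z_0+w) = 0$.

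Thus $z_0+V$ lies in the zero set, and so $V$ is tangent to it at $z_0$. That is, $V \cdot \nu(p) = 0$. Since this holds for a dense set of $p$, we get $V \cdot V = 0$.
\end{proof}

\section{Stability of submanifolds of codimension two} \label{sec:stability}

We now construct the imaginary translates of a submanifold and compute their volume. We then prove the main theorem, and we close with some consequences and two questions.

\subsection{Extrinsic geometry of imaginary translates} \label{sec:translates}

Let $f \colon L \to T$ be a real analytic immersion of a closed connected oriented $(n-2)$-manifold. Extend $f$ holomorphically to a complexification of $L$. The null normal lines $\C\nu$ extend to a holomorphic line bundle, and the identities $\nu \cdot \nu = 0$ and $\nu \cdot df = 0$ persist. On a small neighbourhood $Z$ of $L$ in the total space of this bundle, the map
\[ \iota \colon Z \to \C^n/\Lambda, \qquad \iota(y, t\nu(y)) = f(y) + t\nu(y), \]
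is a holomorphic immersion. Since also $\nu \cdot d\nu = 0$, its tangent space is $\{ w : w \cdot \nu(y) = 0 \}$. So $\iota$ is an immersed null hypersurface.

The real vectors in this tangent space form an $(n-2)$-plane, so $\imag\iota \colon Z \to \R^n$ is a submersion. The compact manifold $L$ is a component of its fibre over $0$. After shrinking $Z$, we can therefore identify it smoothly with $L \times B_r$ so that $\imag\iota$ is the projection. Then $Z$ is connected, and $\iota \colon Z \to \cT(B_r)/\Lambda$ is proper.

\begin{defn}
The \emph{imaginary translates} of $f$ are the immersions $f_b = \real\iota(\cdot,b) \colon L \to T$, for $b \in B_r$. We write $H_b$ for the mean curvature vector of $f_b$, and $F(b) = \Vol(f_b)$.
\end{defn}

Let $\lambda$ be an adapted function for a local sheet of $\iota$. The corresponding piece of $f_b$ is the zero set of $x \mapsto \lambda(x+ib)$, and its normal plane is spanned by the real and imaginary parts of $\nabla\lambda$. The trace of the Hessian $M$ over this plane is a multiple of $\ol{\nabla\lambda} \cdot M\nabla\lambda = 0$. Taking the Laplacian of $\lambda = 0$ along $f_b$, we find $\Box\lambda + \nabla\lambda \cdot H_b = 0$. Hence
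\begin{equation} \label{eq:H}
|\Box\lambda|^2 = \tfrac12 |\nabla\lambda|^2 \, |H_b|^2 \qquad \text{on $\{ \lambda = 0 \}$.}
\end{equation}

\begin{prop} \label{prop:laplacian}
The volume of the imaginary translates satisfies
\begin{equation} \label{eq:laplacian}
\Delta F(b) = 2 \int_L |H_b|^2 \, \mathsf{vol}_{f_b}.
\end{equation}
\end{prop}
\begin{proof}
Let $\delta$ be the Dirac measure on $\C$. For each sheet, consider the distributions
\[ G_{jl} = \frac{1}{\pi} \partial_j \ol\partial_l \log|\lambda|^2 = \partial_j\lambda \; \ol{\partial_l\lambda} \; \delta(\lambda). \]
They do not depend on the choice of $\lambda$, so their sums over the sheets are defined on all of $\cT(B_r)/\Lambda$. By the coarea formula, on each slice $\imag z = b$ the measure $\frac12 |\nabla\lambda|^2 \delta(\lambda)$ is the volume measure of $f_b$. So the integral of $\sum_j G_{jj}$ over $x \in T$ is $2F(b)$.

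Since $\nabla\lambda \cdot \nabla\lambda = 0$, no derivatives of $\delta$ survive in the two computations
\[ \sum_l \ol\partial_l G_{jl} = \partial_j\lambda \; \ol{\Box\lambda} \; \delta(\lambda), \qquad \sum_{j,l} \partial_j \ol\partial_l G_{jl} = |\Box\lambda|^2 \delta(\lambda). \]
By~\eqref{eq:H}, the integral of the last expression over $x \in T$ is $\int |H_b|^2$. On the other hand, the definition of $G_{jl}$ gives
\[ \sum_{j,l} \partial_l \ol\partial_j G_{jl} = \sum_{j,l} \partial_l \ol\partial_l G_{jj}. \]
After integration over $x$, both $\partial_j\ol\partial_l$ and $\partial_l\ol\partial_j$ become $\frac14 \partial^2/\partial b_j \partial b_l$. Hence $\int |H_b|^2 = \frac14 \Delta(2F)$.
\end{proof}

\begin{rmk}
The normal velocity of $t \mapsto f_{tb}$ is the normal component of $b$, rotated through a right angle. These are the variations used by Micallef~\cite{M1}, and summing the second variation over a family of fields goes back to Simons; see~\cite{LS}. Equation~\eqref{eq:laplacian} is a nonlinear form of that sum. Rotation in the normal plane is the formal complex structure on the space of submanifolds of codimension two, studied for knots by Brylinski~\cite{Br} and Lempert~\cite{Le}, and $b \mapsto f_b$ is the complexification of the action by translations. Equation~\eqref{eq:H} is the relation of Baird and Eells~\cite{BE} between harmonic morphisms and minimal fibres.
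\end{rmk}

\subsection{The main theorem: local minimizers are calibrated}

\begin{defn} \label{defn:stable}
Let $f \colon L \to T$ be a smooth immersion of a closed manifold. We say that $f$ is a \emph{local minimum of volume} if $\Vol(f') \geq \Vol(f)$ for all $f'$ in some $C^{\infty}$ neighbourhood of $f$. For even $k \geq 2$, we say that $f$ is \emph{stable to order $k$} if every smooth variation $f^t$ of $f$ satisfies
\[ \liminf_{t \to 0} \, t^{-k} \big( \Vol(f^t) - \Vol(f) \big) \geq 0. \]
Stability to order two says exactly that $f$ is a stable minimal immersion.
\end{defn}

\begin{thm} \label{thm:main}
Let $T = \R^n/\Lambda$ be a flat torus with $n \geq 4$, and let $f \colon L \to T$ be a smooth immersion of a closed connected oriented manifold of dimension $n-2$. The following are equivalent.
\begin{enumerate}
\item[(a)] The immersion $f$ is stable to order $2(n-3)$.
\item[(b)] The immersion $f$ is a local minimum of volume.
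\item[(c)] The immersion $f$ minimizes volume in its homology class.
\item[(d)] The immersion $f$ is calibrated by the parallel form $\star\omega$, where $\omega$ is the K\"ahler form of an orthogonal complex structure on a subspace of $\R^n$.
\end{enumerate}
\end{thm}
\begin{proof}
The implications (d) $\Rightarrow$ (c) $\Rightarrow$ (b) $\Rightarrow$ (a) are immediate. Assume (a). Then $f$ is minimal, hence real analytic, and Section~\ref{sec:translates} applies. Constants in this proof may depend on $f$.

\emph{Step 1: we have $H_b = O(|b|^{n-2})$.} Suppose not. Let $m$ be the degree of the first Taylor coefficient of $H_b$ at $b=0$ which is not identically zero on $L$, so that $1 \leq m \leq n-3$. Then $\|H_b\|_{C^1} = O(|b|^m)$. As $s \to 0$, the mean of $\int |H_b|^2$ over the sphere $|b| = s$ is $c s^{2m} + O(s^{2m+1})$ with $c > 0$. By~\eqref{eq:laplacian}, the mean of $F(b) - F(0)$ over the same sphere is $O(s^{2m+2})$. For $0 < \tau \leq 1$ and small $b$, the first variation formula gives
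\[ P(b) := \Vol(f_b + \tau H_b) - \Vol(f) \leq F(b) - F(0) - \tau \int |H_b|^2 + C\tau^2 \|H_b\|_{C^1}^2. \]
Fix $\tau$ small. Then the mean of $P$ over $|b| = s$ is at most $-\frac12 c\tau s^{2m}$ for small $s$. So the first nonzero homogeneous term in the Taylor series of the smooth function $P$ has degree at most $2m$, and its spherical mean is not positive. It therefore takes a negative value at some unit vector $b$. The variation $f^t = f_{tb} + \tau H_{tb}$ then contradicts (a), since $2m \leq 2(n-3)$.

\emph{Step 2: every adapted function satisfies $\Box\lambda = 0$.} Let $z$ be a point of $f(L)$ on the sheet defined by $\lambda$. The line $z + t\nabla\lambda(z)$ lies in this sheet, and its imaginary part is $O(|t|)$. By Step 1 and~\eqref{eq:H}, the function $\Box\lambda$ is $O(|t|^{n-2})$ along the line. Expanding~\eqref{eq:riccati} in $t$, we get
\[ \tr M(z)^j = 0 \qquad \text{for $1 \leq j \leq n-2$}. \]
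Since $M(z)$ has at most $n-2$ nonzero eigenvalues, it is nilpotent. By~\eqref{eq:riccati} again, $\Box\lambda$ vanishes along the line. So it vanishes at $f(y) + t\nu(y)$ for real $y$ and small complex $t$, and by analytic continuation it vanishes on all of $Z$, for every choice of adapted function. As $\Box\lambda$ is constant in the direction $e$, it is identically zero. In particular $\Box\log\lambda = 0$.

\emph{Step 3: the hypersurface is the zero set of a harmonic theta function.} The proper immersion $\iota$ defines an effective divisor on $\cT(B_r)/\Lambda$. This manifold is a logarithmically convex Reinhardt domain in $(\C^*)^n$, so it is Stein, and it is homotopy equivalent to $T$. A holomorphic line bundle on a Stein manifold is determined by its first Chern class~\cite{H1}. Hence our divisor is the divisor of a holomorphic function $\Phi$ on $\cT(B_r)$ which satisfies~\eqref{eq:automorphy} for some $E$ and $\chi$.

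Locally, $\Phi$ is a product of adapted functions and a nonvanishing factor. So by Step 2 the function $\Box\log\Phi$ is holomorphic, and by~\eqref{eq:automorphy} it is periodic. Write it as $-a + \sum_{k \neq 0} q_k e^{2\pi i k \cdot z}$, with $k \in \Lambda^*$. Multiplying $\Phi$ by
\[ \exp\Big( \sum_{k \neq 0} \frac{q_k}{4\pi^2|k|^2} \, e^{2\pi i k \cdot z} \Big), \]
we obtain a harmonic theta function with the same divisor.

By Theorem~\ref{thm:entire}, this function is entire. By Theorem~\ref{thm:isotropic}, the normal vectors of $\iota$ span an isotropic subspace. They include the null normals of $f$, so Lemma~\ref{lemma:isotropic} gives (d).
\end{proof}

\subsection{Consequences of the main theorem}

\begin{ex}[Even dimensions]
Let $n = 2m$. By Example~\ref{ex:calibration}, a local minimizer is a complex hypersurface for some orthogonal complex structure on $T$. In the notation of~\cite{KM}, it therefore satisfies
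\[ \mathfrak{hol}(\wh\nabla) \subset \mathfrak u(m-1) \oplus \mathfrak u(1) \qquad \text{and} \qquad B_u \in \mathfrak u(m). \]
So in this setting the $\mathrm H$-structure and the infinitesimally calibrated condition, which are hypotheses in the questions of~\cite{KM}, follow from local minimality, together with the global calibration. For $m=2$, condition (a) is ordinary stability, and we recover Micallef's theorem for immersed surfaces in flat $4$-tori.
\end{ex}

\begin{ex}[Odd dimensions]
If $n$ is odd, then $W^{\perp} \neq 0$, so a local minimizer is invariant under a one-parameter group of translations. For example, a closed oriented $3$-fold in a flat $5$-torus which is stable to order four lifts to the product of a line with a holomorphic curve in $\C^2$.
\end{ex}

Let $\Theta(f) = \int_L \nu_1 \wedge \nu_2 \; \mathsf{vol}_f$, regarded as a skew-adjoint endomorphism of $\R^n$. It is the Hodge dual of the integral of the unit tangent $(n-2)$-vector, so it depends only on the homology class of $f$.

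\begin{cor}
If $f$ is as in Theorem~\ref{thm:main} and is a local minimum of volume, then
\[ \Vol(f) = \tfrac12 \tr \sqrt{-\Theta(f)^2}. \]
In particular, homologous local minimizers have equal volume, and no local minimizer is null-homologous.
\end{cor}
\begin{proof}
Let $P$ be the integral over $L$ of the orthogonal projection onto the normal plane. The normal planes are complex lines in $(W,J)$, so $P$ commutes with $J$ and $\Theta(f) = \pm JP$. Hence $-\Theta(f)^2 = P^2$, with $P \geq 0$ and $\tr P = 2\Vol(f)$.
\end{proof}

The theorem also applies to complete periodic submanifolds of Euclidean space. Let $\wt f \colon \wt L \to \R^n$ be a lift of $f$ to the covering of $L$ with deck group $f_*\pi_1(L) \subset \Lambda$.

\begin{cor}
Let $f$ be as in Theorem~\ref{thm:main}. Suppose that, for some $\eps > 0$, no compactly supported perturbation of $\wt f$ of $C^1$ norm less than $\eps$ decreases the volume. Then $\wt f$ is calibrated by a constant form $\star\omega$, and so it is area-minimizing in $\R^n$.
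\end{cor}
\begin{proof}
Suppose not. By Theorem~\ref{thm:main}, there are maps $X \colon L \to \R^n$ of arbitrarily small $C^1$ norm with $\Vol(f+X) = \Vol(f) - c$, where $c > 0$. Let $q$ be the rank of the deck group. Then $q \geq 1$, since $\wt f$ is minimal and so $\wt L$ is noncompact. Lift $X$ to $\wt L$, and multiply it by a cutoff function on $\R^n$ with gradient at most $2$, equal to $1$ on $B_R$ and to $0$ outside $B_{R+1}$. The number of fundamental domains on which the cutoff is $1$ is comparable to $R^q$, and the number on which it varies is $O(R^{q-1})$. So the volume decreases for large $R$, which is a contradiction.
\end{proof}

\subsection{Stability to second order}

If $f$ is only stable in the ordinary sense, then Step 1 of the proof of Theorem~\ref{thm:main} gives $H_b = O(|b|^2)$, and Step 2 gives $\tr M^2 = 0$. Geometrically, the complex valued second fundamental form $A \cdot \nu$ and its square are both traceless. This implies nilpotency when $n=4$, but not, by linear algebra alone, when $n \geq 5$. Our argument therefore leaves the following open.

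\begin{quest}
For $n \geq 5$, is stability to order two equivalent to the conditions of Theorem~\ref{thm:main}?
\end{quest}

The results of Section~\ref{sec:theta} allow arbitrary singularities. Smoothness of $L$ was used only to construct the first small tube of imaginary translates and to show that they are minimal.

\begin{quest}
Let $S$ be an integral cycle of codimension two in a flat torus, which has least mass among all cycles close to it in the flat norm. Is $S$ a sum of cycles, each calibrated by a parallel form?
\end{quest}

\end{document}
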